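\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{property}[theorem]{Property}
\newtheorem{definition}{Definition}
\newcommand{\head}[1]{\smallskip\noindent\textbf{#1}}

\title{Book Embeddings of Graphs\\with Few Crossings per Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{book thickness} of a graph is the least number of crossing-free pages over which its edges can be distributed, once its vertices have been suitably ordered along a line. Bekos et al.\ bounded this parameter for $k$-framed graphs, whose crossings are confined to the small faces of a planar skeleton, and asked whether a bound exists for all graphs that can be drawn with at most $h$ crossings per edge. The question was open already for $h=2$. We answer it: $O(h\log h)$ pages suffice, regardless of the number of vertices, and a similar bound holds on every surface. For $k$-framed and $k$-map graphs, we also lower the best known upper bound from $3k+O(1)$ to $\frac52k+O(1)$, and we raise the lower bound from $\lfloor\frac34k\rfloor$ to $\frac{11}{12}k-O(1)$.
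\end{abstract}

\section{Introduction}

A \emph{book embedding} of a graph arranges its vertices on a line, the \emph{spine}, and distributes its edges over half-planes bounded by this line, the \emph{pages}, so that edges on a common page do not cross. The least possible number of pages is the \emph{book thickness}, or \emph{stack number}, of the graph. Yannakakis~\cite{Yan} showed that four pages suffice for planar graphs. The book thickness is also bounded on every surface~\cite{Mal} and, more generally, in every proper minor-closed family~\cite{Bla}.

Much less is known when crossings are allowed. A graph is \emph{$(g,h)$-planar} if it can be drawn on a surface of Euler genus at most $g$ with at most $h$ crossings per edge, and \emph{$h$-planar} if it is $(0,h)$-planar. The $1$-planar graphs have bounded book thickness~\cite{ABK,BBKR}, and the current bound is ten~\cite{Bra1}. Bekos, Da~Lozzo, Griesbach, Gronemann, Montecchiani and Raftopoulou~\cite{Bek} extended this line of work to \emph{partial $k$-framed} graphs, in which all crossings lie in faces of degree at most $k$ of a crossing-free skeleton. They gave a bound of $6\lceil k/2\rceil+5$ pages (a later correction, reported in~\cite{Bra}, raises the constant $5$ to $7$). Brandenburg~\cite{Bra} obtained $6\lfloor k/2\rfloor+5$ pages, also for $k$-map graphs, and showed that $\lfloor 3k/4\rfloor$ pages may be needed.

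All these constant bounds rely on a crossing-free skeleton, which a general $h$-planar graph does not have. For $h\ge2$, the best known bound on $n$ vertices is $O(h\log n)$, due to Dujmovi\'c and Frati~\cite{DF}; for $(g,h)$-planar graphs their bound is $O((g+1)h\log n)$. Whether the dependence on $n$ can be removed is asked in~\cite{Bek} and recorded as open in~\cite{DMY,Pup}.

\head{Our contribution.} We remove both the skeleton and the dependence on $n$.

\begin{theorem}\label{th:main}
Let $g\ge0$, $h\ge2$ and $t=(g+1)h$. The book thickness of a $(g,h)$-planar graph is $O(t\log t)$.
\end{theorem}

\begin{corollary}
For $h\ge 2$, the book thickness of an $h$-planar graph is $O(h\log h)$.
\end{corollary}

When a skeleton is available, a different construction improves the leading term of the bounds in~\cite{Bek,Bra}.

\begin{theorem}\label{th:framed}
The book thickness of a partial $k$-framed graph is at most $5\lfloor k/2\rfloor+25$.
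\end{theorem}

\begin{corollary}\label{co:map}
The book thickness of a $k$-map graph is at most $5\lfloor k/2\rfloor+25$.
\end{corollary}

\noindent These bounds are smaller than Brandenburg's for every $k\ge42$. We complement them as follows.

\begin{theorem}\label{th:lower}
For every $k\ge6$, some graph that is both partial $k$-framed and a $k$-map graph has book thickness greater than $\frac{11}{2}\lfloor k/6\rfloor-1$.
\end{theorem}

\head{Paper organization.} Section~\ref{sec:prelim} collects definitions and tools. Theorems~\ref{th:main} and~\ref{th:framed} are proved in Sections~\ref{sec:main} and~\ref{sec:framed}, which are independent of each other. Section~\ref{sec:map} treats map graphs and the lower bound, and Section~\ref{sec:open} discusses the remaining gaps.

\section{Preliminaries}\label{sec:prelim}

\head{Drawings.} Edges are drawn as Jordan arcs that contain no vertex other than their ends, and no three edges cross at one point. The \emph{planarization} of a drawing has a new vertex of degree four at each crossing. A graph is \emph{$k$-framed} if it has a drawing in the plane whose uncrossed edges form a simple biconnected spanning subgraph, the \emph{skeleton}, with faces of degree at most $k$. Its subgraphs are \emph{partial $k$-framed}.

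\head{Book embeddings.} Fix a linear ordering $<$ of the vertices. Two vertex sets, and in particular two edges, \emph{cross} if there are $a<b<c<d$ with $a,c$ in one set and $b,d$ in the other. A \emph{twist} is a set of pairwise crossing edges. A twist is a matching, all its left ends precede all its right ends, and its left and right ends appear in the same order.

In any ordering, a clique on $m$ vertices fits in $\lceil m/2\rceil$ pages~\cite{BK}. The crossing graph of the edges is a circle graph, so Davies' bound on the chromatic number of circle graphs gives the following.

\begin{theorem}[Davies~\cite{Dav}]\label{th:davies}
If every twist of an ordering has at most $\omega\ge2$ edges, then this ordering admits a book embedding on at most $2\omega\log_2\omega+2\omega\log_2\log_2\omega+10\omega$ pages.
\end{theorem}

\head{Plane trees.} Let $T$ be a rooted spanning tree of a plane graph $H$, and let $T(z)$ be the \emph{root path} of $z$, that is, the path of $T$ from $z$ to the root. Walk around $T$ in the plane, starting at the root, and let $\prec$ order the vertices by their first visit. The descendants of any vertex form an interval of $\prec$. We say that the pairs $\{a,c\}$ and $\{b,d\}$ \emph{alternate} if they cross in $\prec$. The next lemma is a standard consequence of planarity.

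\begin{lemma}\label{lem:jordan}
Let $\{a,c\}$ and $\{b,d\}$ alternate, and let $X\ni a,c$ and $Y\ni b,d$ be disjoint connected subgraphs of $H$. Then $X$ meets $T(b)\cup T(d)$, or $Y$ meets $T(a)\cup T(c)$.
\end{lemma}
\begin{proof}
Suppose not, and say $a\prec b\prec c\prec d$. The subtree $U=(T(a)\cup T(c))\cap(T(b)\cup T(d))$ is disjoint from $X$ and $Y$. A common ancestor of $a$ and $c$ is an ancestor of $b$, and a common ancestor of $b$ and $d$ is an ancestor of $c$. Hence the four root paths are pairwise disjoint outside $U$.

Contract $U$ to a vertex $z$. The four paths leave $z$ in the cyclic order $a,b,c,d$. The paths to $a$ and $c$ together with $X$ contain a cycle through $z$, and so do the paths to $b$ and $d$ together with $Y$. These cycles cross at $z$ and are otherwise disjoint, which is impossible in the plane.
\end{proof}

\section{Proof of Theorem 1}\label{sec:main}

By Theorem~\ref{th:davies}, it suffices to find an ordering whose twists have $O((g+1)h)$ edges. From the peeling technique of Heath~\cite{Hea} and Yannakakis~\cite{Yan} we take the idea of nesting inner parts into outer ones, with alternating orientation. The use of short pieces of breadth-first root paths as barriers goes back to planar separators~\cite{LT} and also underlies~\cite{DF}.

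\head{Overview.} We peel the planarization into levels that are thicker than any edge is long. The main new step is to place a vertex according to the deepest region that one of its \emph{edges} reaches, at the position where that edge enters the region. We then show that a twist cannot contain many edges that stay away from one another and from one another's barriers. Since an edge and its barriers have only $O(h)$ relevant vertices, twists are small. We treat the plane in Section~\ref{ssec:plane} and other surfaces in Section~\ref{ssec:surface}.

\subsection{Base case: Drawings in the plane}\label{ssec:plane}

\begin{definition}
Let $\ell\ge2$ be even. An \emph{$\ell$-model} of a graph $G$ consists of a connected rooted plane bipartite graph $H$ and a path $P_e$ of $H$ for every edge $e$ of $G$. The \emph{depth} $d(z)$ is the distance from $z$ to the root. We require that:
\begin{enumerate}[(i)]
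\item vertices of odd depth have degree two, and the vertices of $G$ are vertices of $H$ of even depth;
\item $P_e$ joins the ends of $e$, has at most $\ell$ edges, and has no inner vertex in $V(G)$;
\item every vertex outside $V(G)$ lies on at most two of the paths $P_e$.
\end{enumerate}
\end{definition}

An $h$-planar graph has a $(2h+2)$-model. To obtain it, take the planarization, add edges to make it connected, subdivide every edge once, and choose a vertex of $G$ as the root. So the case $g=0$ follows from the next statement.

\begin{lemma}\label{lem:plane}
A graph with an $\ell$-model has an ordering in which every twist has at most $4640\ell$ edges.
\end{lemma}

Fix a model and a breadth-first search tree $T$ of $H$, define $\prec$ as in Section~\ref{sec:prelim}, and let $r=3\ell$. A \emph{region of level $i\ge0$} is a connected component of the subgraph induced by the vertices of depth at least $ir$. The only region of level $0$ is $H$. A region of level $i\ge1$ lies in a unique region of level $i-1$, its \emph{parent}, so the regions form a rooted tree.

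Let $R$ be a region of level $i\ge1$. Its \emph{gates} are the vertices outside $R$ that have a neighbor in $R$. A gate has the odd depth $ir-1$. It therefore has exactly two neighbors, one of depth $ir-2$ and one in $R$. Let $\overline R$ be $R$ together with its gates, and set $\overline H=H$. Distinct regions $R,R'$ of the same level have $\overline R\cap\overline{R'}=\emptyset$. Comparing depths also gives the following.

\begin{property}\label{prp:gate}
If $R$ has level $i\ge1$ and $d(z)<ir$, then $T(z)\cap\overline R\subseteq\{z\}$.
\end{property}

We denote by $\alpha(R)$ and $\beta(R)$ the first and the last gate of $R$ in $\prec$. Among regions of the same level, $R$ is \emph{earlier} than $R'$ if $\alpha(R)\prec\alpha(R')$.

\subsubsection{Linear ordering}

For $v\in V(G)$, let $S(v)$ be the union of $v$ and all paths $P_e$ with $e$ incident to $v$. Gates have degree two and are not vertices of $G$. Hence $S(v)$ meets a region $R$ if and only if it meets $\overline R$.

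Among the regions that $S(v)$ meets, take those of maximum level. The earliest of them is the \emph{home} $R(v)$ of $v$. We define a path $\sigma(v)\subseteq S(v)$ starting at $v$, whose last vertex $p(v)$ is the \emph{port} of $v$. If $v\in R(v)$, then $\sigma(v)$ consists of $v$ alone. Otherwise, choose an edge $e$ at $v$ such that $P_e$ meets $R(v)$, and follow $P_e$ from $v$ to its first vertex in $\overline{R(v)}$; this vertex is a gate. In both cases, if $R(v)$ has level $i$, then $d(p(v))<(i+1)r$.

The ordering $<$ is given by three rules.
\begin{enumerate}[\bf R.1]
\item The \emph{items} of a region $A$ are the vertices of $G$ with home $A$ and the children of $A$. The \emph{key} of a vertex $v$ is $p(v)$, and the key of a child $C$ is $\alpha(C)$.
\item The items of $A$ are listed by key, increasingly in $\prec$ if the level of $A$ is even and decreasingly if it is odd. Ties are broken arbitrarily.
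\item Starting from the list of $H$, every region is recursively replaced by its own list.
\end{enumerate}
The vertices whose home is $A$ or a descendant of $A$ form an interval $I(A)$ of the spine.

\subsubsection{Bounding the twists}

For an edge $e=uv$, let $K_e=\sigma(u)\cup P_e\cup\sigma(v)$. This is a connected subgraph of $S(u)\cup S(v)$ that contains both ports. If $R(u)=R(v)$, we call $e$ \emph{local}, and this common home is its \emph{host}. All other edges are \emph{linking}.

\begin{lemma}\label{lem:types}
The ends of a linking edge $e$ can be named $u$ and $v$ so that $C=R(v)$ is a child of a region $A$, and $R(u)$ is either $A$ or a child of $A$ later than $C$. Moreover, $K_e\cap\overline C=\{p(v)\}$, and $p(v)$ is a gate of $C$.
\end{lemma}
\begin{proof}
Let $v$ be the end whose home has the larger level or, if the levels agree, is earlier. Then $C$ has some level $i\ge1$; let $A$ be its parent. The connected graph $S(u)\cup S(v)$ meets $C$ and has diameter at most $3\ell=r$. All its vertices thus have depth at least $(i-1)r$, so it lies in $A$. This proves the claim on $R(u)$.

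By the choice of $R(u)$, the graph $S(u)$ misses $C$, and hence $\overline C$. It contains $\sigma(u)$ and $P_e$, and in particular $v$. So $\sigma(v)$ starts outside $\overline C$ and stops at its first gate of $C$.
\end{proof}

We call $v$ the \emph{head} of $e$, $u$ its \emph{tail}, and $A$ its \emph{host}, and we write $C_e=R(v)$ and $q_e=p(v)$. The next lemma says that $K_e$ can reach another child of the host only through one of two root paths.

\begin{lemma}\label{lem:sibling}
Let $e$ be a linking edge, and let $D\ne C_e$ be a child of its host. If $K_e$ meets $\overline D$, then it meets $T(\alpha(D))\cup T(\beta(D))$.
\end{lemma}
\begin{proof}
For some end $w$ of $e$, the graph $S(w)$ meets $D$. The home of $w$ is then a child of the host that is not later than $D$. By Lemma~\ref{lem:types}, $C_e$ is earlier than $D$.

Let $Y$ consist of $D$, $\alpha(D)$ and $\beta(D)$. If $\alpha(D)\prec q_e\prec\beta(D)$, then $\{\alpha(C_e),q_e\}$ and $\{\alpha(D),\beta(D)\}$ alternate. By Property~\ref{prp:gate}, the subgraphs $\overline{C_e}$ and $Y$ would then contradict Lemma~\ref{lem:jordan}. So $q_e$ does not lie between $\alpha(D)$ and $\beta(D)$.

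Let $X$ be a path in $K_e$ that starts at $q_e$ and stops at its first vertex $z$ in $\overline D$, which is a gate. If $z\in\{\alpha(D),\beta(D)\}$, we are done. Otherwise $X$ and $Y$ are disjoint, and $\{q_e,z\}$ alternates with $\{\alpha(D),\beta(D)\}$. By Property~\ref{prp:gate}, $Y$ misses $T(q_e)\cup T(z)$. Lemma~\ref{lem:jordan} now gives the claim.
\end{proof}

The \emph{marks} of an edge are the ports of its ends, together with $\alpha(D)$ and $\beta(D)$ for each child $D$ of its host that is the home of one of its ends. An edge has at most six marks. Two edges $e,f$ with the same host are \emph{far} if $K_e$ misses $K_f$ and the root paths of all marks of $f$, and the same holds with $e$ and $f$ exchanged.

\begin{lemma}\label{lem:far}
A twist of pairwise far edges with a common host has at most five edges.
\end{lemma}
\begin{proof}
Let $A$ be the host. If the twist contained two local edges $e,f$, their pairs of ports would alternate by Rule~R.2. Then $K_e$ and $K_f$ would contradict Lemma~\ref{lem:jordan}. It remains to show that there are at most four linking edges.

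Let $e$ be a linking edge with tail $u$. If $R(u)=A$, set $Q_e=K_e$ and $\kappa_e=p(u)$. Otherwise, set $Q_e=K_e\cup\overline{R(u)}$ and $\kappa_e=\alpha(R(u))$. Thus $\kappa_e$ is the key of the item of $A$ that contains $u$. The graph $Q_e$ is connected, contains $\kappa_e$, and meets $\overline{C_e}$ exactly in $q_e$.

Let $e,f$ be two linking edges of the twist. Suppose that a child $D\neq C_e$ of $A$ is the home of an end of $f$. By Lemma~\ref{lem:sibling} and farness, $K_e$ misses $\overline D$. In particular, $D$ is not the home of the tail of $e$. By symmetry, a child of $A$ can be the home of an end of $e$ and of an end of $f$ only if it equals both $C_e$ and $C_f$. We obtain (a) below, while (b) follows from farness and Property~\ref{prp:gate}.
\begin{enumerate}[(a)]
\item $Q_e$ and $Q_f$ are disjoint. If $C_e\ne C_f$, then so are $Q_e\cup\overline{C_e}$ and $Q_f\cup\overline{C_f}$.
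\item For $z\in\{\kappa_f,q_f,\alpha(C_f)\}$, the path $T(z)$ misses $K_e$, and $T(z)\cap\overline D\subseteq\{z\}$ for every child $D$ of $A$.
\end{enumerate}

Suppose that $C_e\ne C_f$. The four ends then lie in four distinct items of $A$. Since $e$ and $f$ cross, the pairs of keys $\{\kappa_e,\alpha(C_e)\}$ and $\{\kappa_f,\alpha(C_f)\}$ alternate. By (a) and (b), the subgraphs $Q_e\cup\overline{C_e}$ and $Q_f\cup\overline{C_f}$ contradict Lemma~\ref{lem:jordan}. Hence all linking edges of the twist have their heads in the same home $C$.

Suppose that there are five of them. Their heads lie in $I(C)$ and their tails outside it, so three of the tails lie on the same side of $I(C)$. For these three edges, tails and heads appear in the same order on the spine. The lists of $A$ and $C$ are sorted in opposite directions. We can therefore index the three edges by $1,2,3$ so that
\[
\kappa_1\prec\kappa_2\prec\kappa_3\qquad\text{and}\qquad q_3\prec q_2\prec q_1 .
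\]
Let $J_j$ be the interval of $\prec$ with ends $\kappa_j$ and $q_j$. By the displayed orders, no two of these intervals are disjoint. By (a), (b) and Lemma~\ref{lem:jordan} applied to the graphs $Q_j$, no two of the pairs $\{\kappa_j,q_j\}$ alternate. So the intervals are nested, say $J_a\supset J_b\supset J_c$.

Now $\{q_a,q_c\}$ alternates with $\{\kappa_b,q_b\}$. Let $Y$ consist of $C$, $q_a$ and $q_c$. It is connected and disjoint from $Q_b$. By (a) and (b), $Y$ misses $T(\kappa_b)\cup T(q_b)$, and $Q_b$ misses $T(q_a)\cup T(q_c)$. This contradicts Lemma~\ref{lem:jordan}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plane}]
Let $e,f$ be crossing edges with distinct hosts $A,A'$. The intervals $I(A)$ and $I(A')$ intersect, so we may assume that $A'$ is a proper descendant of $A$. Both ends of $f$ lie in $I(A')$, and hence so does an end of $e$. The home of this end is $A$ or a child of $A$, so $A'$ is a child of $A$. As the regions form a tree, the edges of a twist have at most two hosts.

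Consider now a twist $M$ whose edges have a common host, of level $i$. The homes of their ends have level $i$ or $i+1$. So all graphs $K_e$ with $e\in M$ lie in the window of depths $[(i-1)r,(i+2)r)$. For $f\in M$, let $\Gamma_f$ consist of the vertices of $K_f$ and the vertices in this window on the root paths of the marks of $f$. Then
\[
|\Gamma_f|\le(3\ell+1)+6\cdot3r\le58\ell .
\]

Every vertex $z$ of $H$ lies in at most four graphs $K_e$ with $e\in M$. Indeed, if $z\in V(G)$, then $z$ must be an end of $e$. Otherwise, $z$ lies on at most two paths $P_{e'}$, and $e$ must share an end with such an edge $e'$; for each $e'$, at most two edges of the matching $M$ do so.

Hence each $\Gamma_f$ meets at most $232\ell$ of the graphs $K_e$, including $K_f$. The graph on $M$ that joins the pairs that are not far thus has average degree at most $464\ell-1$. By Tur\'an's theorem, $M$ contains at least $|M|/(464\ell)$ pairwise far edges. Lemma~\ref{lem:far} gives $|M|\le2320\ell$, and the factor two for the hosts completes the proof.
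\end{proof}

\subsection{General case: Drawings on surfaces}\label{ssec:surface}

Let $G$ be $(g,h)$-planar, $\ell=2h+2$ and $r=3\ell$. Construct $H$, $T$, $d$ and the paths $P_e$ from the planarization as before. If $H$ is planar, Lemma~\ref{lem:plane} applies. Otherwise, embed $H$ cellularly in a surface of minimum Euler genus; we may assume that this genus is $g\ge1$.

By the tree--cotree decomposition~\cite{Epp}, there are $g$ edges outside $T$ such that the union $Z$ of these edges and the root paths of their ends cuts the surface into a disk. The graph $Z$ has at most $2g$ vertices of each depth. It consists of at most $5g$ paths, with inner vertices of degree two in $Z$, along which the depth is monotone. Cutting along $Z$ yields a plane graph whose outer cycle $W$ consists of two copies of each of these paths.

Similarly to~\cite{DJM}, add a new root in the outer face, and join it to each vertex $z$ of $W$ of even depth by a new path of length $d(z)+2$. In the resulting plane graph $H^+$, every old vertex or copy $z$ has depth $d^+(z)=d(z)+2$. Let $G'$ consist of the vertices of $G$ outside $Z$ and the edges $e$ for which $P_e$ misses $Z$. Then $H^+$ is an $\ell$-model of $G'$. Let $<$ be the ordering of $G'$ from Section~\ref{ssec:plane}.

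Call a region of $H^+$ \emph{heavy} if it meets $W$. The parent of a heavy region is heavy. There are at most $10g$ heavy regions per level, because each monotone path of $W$ meets at most one region of each level. The \emph{piece} of a heavy region $A$ is $I(A)$ minus the intervals of its heavy children. The pieces partition $V(G')$. \emph{Stage} $i$ consists of the pieces of the heavy regions of level $i$ and the vertices $z$ of $G$ in $Z$ with $\lfloor d^+(z)/r\rfloor=i$.

We order $V(G)$ stage by stage, keeping each piece consecutive and internally ordered by $<$. It remains to bound the twists of this new ordering, and we treat the two kinds of edges separately.

\head{Edges of $G'$.} By Lemma~\ref{lem:types}, the stages of the ends of such an edge differ by at most one. A twist therefore meets at most three stages, and thus $O(g)$ pieces. Its left and right ends advance monotonically through the pieces, so its edges fall into $O(g)$ classes according to the pieces $X,Y$ of their ends.

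If $X=Y$, the class is a twist in $<$. Otherwise, one of the two pieces, say $Y$, is contained in an interval of $<$ that misses $X$. The edges whose ends in $X$ lie on the same side of this interval form a twist in $<$. By Lemma~\ref{lem:plane}, each class has $O(h)$ edges.

\head{Edges $e$ such that $P_e$ meets $Z$.} Let $u\notin Z$ be an end of $e$, and let its home have level $i$. In $H^+$, the vertex $u$ is within distance $\ell$ of both $R(u)$ and $W$. So if $i\ge1$, the parent of $R(u)$ is heavy. Hence the stage of $u$ is $i-1$ or $i$, while $ir-\ell\le d^+(u)<(i+1)r$.

It follows that each end of $e$, whether in $Z$ or not, has depth within $2r$ of $r$ times its stage. In particular, the stages of the two ends differ by $O(1)$. A twist of such edges thus meets $O(1)$ consecutive stages, and its paths lie within $O(r)$ consecutive depths. These depths contain $O(gr)$ vertices of $Z$, each of which lies on at most two paths of the twist.

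\smallskip
Altogether, every twist has $O(gh)$ edges. This completes the proof of Theorem~\ref{th:main}.\qed

\section{Proof of Theorem 3}\label{sec:framed}

As in~\cite{Bek,Bra}, we color the faces of the skeleton and give each color its own set of pages. Those papers use six colors. We save one by carrying an already colored face into the next level. This adapts the reuse of pages in Yannakakis' five-page algorithm~\cite{Yan}, and the recursion along a path of faces is reminiscent of Poh's partition of planar graphs into three linear forests~\cite{Poh}.

\begin{lemma}\label{lem:cores}
Let $\Sigma$ be a biconnected loopless plane multigraph. There exist an ordering of its vertices, a \emph{core} for each face, which is a proper subset of the vertices of that face, a coloring of the faces with five colors, and a set of stars assigned to $25$ pages, such that:
\begin{enumerate}[(i)]
\item any two vertices of a face both lie in its core or are joined by an edge of a star;
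\item cores of the same color do not cross, and neither do the vertex sets of stars on the same page.
\end{enumerate}
\end{lemma}

Theorem~\ref{th:framed} follows by applying the lemma to the skeleton. A core has at most $k-1$ vertices, so its clique fits in the $\lfloor k/2\rfloor$ pages that we reserve for its color. The rest of this section proves the lemma.

\subsection{Patches and invariants}

We view $\Sigma$ on the sphere, and we draw auxiliary edges and paths inside its faces as we go. A \emph{patch} $\Pi$ consists of an \emph{outer cycle} $v,u_0,\dots,u_s$ with $s\ge0$ and everything on one side of it, its inside. Patches are biconnected. The vertices $v,u_0,u_s$ are the \emph{corners}, and all other vertices form the \emph{body} $B(\Pi)$. Auxiliary vertices will occur only as corners.

The inner faces $x$ and $x'$ at the outer edges $vu_0$ and $u_sv$ are \emph{special}; they may coincide. The other inner faces are \emph{fresh}. The inner faces will always be parts of distinct faces of $\Sigma$, with which we identify them, and fresh faces will be entire faces of $\Sigma$. A face of $\Sigma$ with no part in $\Pi$ is \emph{external}. It can meet $B(\Pi)$ only in $u_1,\dots,u_{s-1}$.

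Each body is assigned an interval of the spine, in which $u_1<\dots<u_{s-1}$. To process $\Pi$, we define child patches with disjoint bodies. The vertices of $B(\Pi)$ that lie in no child's body are the \emph{junctions}. We split the interval of $\Pi$ among the children and the junctions.

Fresh faces that are fresh in no child are colored now. The core of such a face consists of its vertices in $B(\Pi)$ other than junctions. Every star \emph{serves} a set of faces that contain its center, and all its vertices lie on these faces; a star that would serve no face is omitted. For each junction $w$, we create a star that serves all fresh faces containing $w$, and joins $w$ to their vertices in $B(\Pi)$.

Cores, colored faces and stars are \emph{old} for $\Pi$ if they were created initially or at a proper ancestor of $\Pi$. We maintain the following invariants.
\begin{enumerate}[\bf P.1]
\item Every pair of vertices of a fresh face that includes a corner is joined by an old star. The old stars that serve fresh faces are centered at distinct corners. Each special face is already colored and is served by at most three stars.
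\item A vertex of $B(\Pi)$ that lies on a non-external face lies on the part of this face in $\Pi$.
\item There is a \emph{palette} of two colors that contains the color of every old external face meeting $B(\Pi)$. The special faces have colors outside the palette, and these are distinct if $x\ne x'$.
\item The old stars that serve an external face meeting $B(\Pi)$ occupy at most $11$ pages.
\end{enumerate}

To start, choose an edge $ab$ of $\Sigma$ and double it. The first patch has these two edges as its outer cycle and contains the rest of $\Sigma$. Place $a$ and $b$ first on the spine. For each of them, create a star on its own page that serves all incident faces and joins the center to all their vertices. Give the two special faces distinct colors, and let their cores consist of their vertices other than $a,b$. The invariants hold with a palette of two further colors.

Every core or star created at $\Pi$ will lie in the interval $B(\Pi)$. Patches of which neither is an ancestor of the other have disjoint intervals. To prove (ii), it therefore suffices to compare the new cores and stars with each other and with the old ones that meet $B(\Pi)$. By P.1 and P.4, the old stars meeting $B(\Pi)$ occupy at most $3+6+11=20$ pages, so \emph{five pages are free} for new stars. Similarly, we call a color \emph{free} if it is neither in the palette nor the color of a special face. By P.3, a free color exists, and no old core of a free color meets $B(\Pi)$.

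\subsection{Recursive step}

\head{Case 1: $v$ has no inner edge.} Then $x=x'$. If $s=0$, the patch is a cycle of length two with an empty body and no fresh face, and we stop. Otherwise, draw an edge $u_0u_s$ in $x$. The only child has the outer cycle $u_0,u_1,\dots,u_s$, with $u_0$ in the role of $v$. If the inner face at the outer edge $u_0u_1$ is fresh, it receives a free color. If $s\ge2$, then $u_1$ is a junction; it is placed first, and its star uses a free page.

\head{Case 2: $v$ is joined to some $u_i$ by an inner edge or through a fresh face.} If a fresh face $y$ contains $v$ and some $u_i$, take the least such $i$ for $y$, draw an edge $vu_i$ in $y$, and give $y$ the free color. Otherwise, take an inner edge $vu_i$; the faces on its two sides are then $x$ and $x'$.

The edge $vu_i$ splits $\Pi$ into two children with outer cycles $v,u_0,\dots,u_i$ and $v,u_i,\dots,u_s$. Their bodies are placed in this order. If $0<i<s$, the junction $u_i$ goes between them, and its star uses a free page.

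\head{Case 3: neither of the above.} Then $x\ne x'$, and the fresh faces at $v$ avoid $U=\{u_0,\dots,u_s\}$. So all inner edges at $v$ lie in one block $K$ of $\Pi-U$. Let $C$ be the outer boundary of $K$, which is a cycle or a single edge traversed twice.

A face of $\Pi$ that lies outside $K$ and shares an edge with $C$ meets $U$, since otherwise its boundary would belong to $K$. Moreover, such a face meets $C$ in a single arc. Otherwise, a closed curve through this face and $K$ would cut off another such face from $U$. Let these faces be $y_0=x,y_1,\dots,y_p,y_{p+1}=x'$, in their order around $C$. For $0\le j\le p$, let $v_j\neq v$ be the vertex where the arc of $y_j$ ends and that of $y_{j+1}$ begins.

Set $a(0)=0$ and $a(p+1)=s$. For $1\le j\le p$, let $a(j)$ be the least index such that $u_{a(j)}$ lies on $y_j$. Join each $v_j$ to $u_{a(j)}$ inside $y_j$, and to $u_{a(j+1)}$ inside $y_{j+1}$. By planarity, $a(0)\le\dots\le a(p+1)$. The children are as follows.
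\begin{itemize}
\item[--] For $0\le j\le p$, the patch $\Pi_j$ has the outer cycle $v_j,u_{a(j)},\dots,u_{a(j+1)}$. Its special faces are parts of $y_j$ and $y_{j+1}$.
\item[--] The patch $\Pi^*$ consists of $K$ and a new path $v_0,c',c,v$ drawn in $x$. Its outer cycle starts with $c$ and $v$, follows the arcs of $y_{p+1},y_p,\dots,y_1$ to $v_0$, and ends with $c'$. Its body is $V(K)\setminus\{v\}$, and its only special face is a part of $x$.
\end{itemize}
The junctions are the vertices $u_{a(j)}$ with $0<a(j)<s$. Besides their stars, we create for each $j$ a star $L_j$ that serves the fresh faces of $\Pi_j$ containing $v_j$, and joins $v_j$ to their vertices in $B(\Pi_j)$.

We place $B(\Pi^*),B(\Pi_0),\dots,B(\Pi_p)$ in this order. A junction $u_i$ goes immediately before $B(\Pi_j)$, where $j$ is the largest index with $a(j)=i$. Let $J_j$ consist of $B(\Pi_j)$ and the junction assigned to it in this way, if any. Then
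\[
v_p<\dots<v_0<J_0<\dots<J_p .
\]
For $j\le j'$, the \emph{sector} $[j,j']$ is the union of the spine interval from $v_{j'}$ to $v_j$ with $J_j\cup\dots\cup J_{j'}$. Sectors with disjoint index ranges are nested, so they do not cross.

\emph{Colors.} Color $y_p,y_{p-1},\dots,y_1$ alternately with the free color and the color of $x'$, starting with the free color. The core of $y_j$ lies in the sector $[j-1,j]$, so new cores of equal color do not cross. By P.2, every vertex of $x'$ in $B(\Pi)$ lies in $J_p$, equals $v_p$, or precedes $v_p$. Hence the core of $x'$ crosses the core of no $y_j$ with $j<p$. By P.3, no other old core of these two colors meets $B(\Pi)$.

\emph{Pages.} The star $L_j$ lies in $[j,j]$, so all these stars can share a free page. Let $w_1,\dots,w_q$ be the junctions from left to right, with $w_t\in J_{m_t}$. Set $m_t=0$ for $t\le0$ and $m_t=p$ for $t>q$. A fresh face containing $w_t$ equals $y_j$ or lies in $\Pi_j$ for some $j$ with $m_{t-1}\le j\le m_t$. Each of its vertices in $B(\Pi)$ lies in $[\max\{j-1,0\},j]$ or is one of $w_{t-1},w_t,w_{t+1}$. So the star of $w_t$ lies in $[m_{t-2},m_{t+1}]$. We can thus assign it to one of the other four free pages according to $t \bmod 4$.

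\subsection{Correctness}

The recursion terminates, because the triple (number of vertices not on the outer cycle, number of vertices, number of faces) decreases lexicographically. Its first entry drops in Case~3, its second in Case~1, and its third in Case~2. Hence every vertex is placed and every face is colored.

Consider a face colored at $\Pi$. The corners and junctions on it are among $u_0,u_1,u_s$ in Case~1, among $v,u_i,u_s$ in Case~2, and among $u_{a(j)},u_{a(j+1)}$ for the face $y_j$ in Case~3. There is always at least one. So its core is a proper subset of its vertices, and it is served by at most three stars. A pair of its vertices that is not inside the core includes a corner or a junction, and is therefore joined by a star. This proves (i), provided that the invariants pass to the children.

A corner of a child that lies on a fresh face of that child is a corner of $\Pi$, a junction, or the vertex $v_j$ of $\Pi_j$. The old stars, the junction stars and the stars $L_j$ therefore give P.1.

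Let $\Pi'\ne\Pi^*$ be a child. Every inner face of $\Pi$ at a vertex of $B(\Pi')$ has a part in $\Pi'$ that contains this vertex. This gives P.2. It also shows that a face that is external for $\Pi'$ and meets $B(\Pi')$ is external for $\Pi$. So P.4 is inherited, and P.3 holds with the same palette.

For $\Pi^*$, Invariant~P.2 holds because $x$ meets $K$ only in its arc. The body of $\Pi^*$ avoids the outer cycle of $\Pi$. Hence a face that is external for $\Pi^*$ and meets $B(\Pi^*)$ is either $x'$ or a fresh face of $\Pi$. The old ones among them are $x',y_1,\dots,y_p$. They use at most two colors, both different from that of $x$, which gives P.3. Finally, these external faces are served by at most three stars centered at corners of $\Pi$, at most three stars serving $x'$, and the stars created at $\Pi$, which use five pages. This gives P.4 and completes the proof of Lemma~\ref{lem:cores}.\qed

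\section{Map graphs and the lower bound}\label{sec:map}

By a theorem of Chen, Grigni and Papadimitriou~\cite{CGP}, a graph $G$ is a \emph{$k$-map graph} if and only if there is a planar bipartite graph on $V(G)$ and a set of \emph{points} of degree at most $k$, such that two vertices are adjacent in $G$ exactly when they are adjacent to a common point.

\begin{proof}[Proof of Corollary~\ref{co:map}]
We may assume that $G$ has at least three vertices. As in~\cite{Bra}, replace each point of degree at least two by a face bounded by a cycle through its neighbors, and delete the other points. Add edges inside the remaining faces until the plane multigraph is biconnected, and apply Lemma~\ref{lem:cores}. Every edge of $G$ joins two vertices of a face that replaces a point, and the core of such a face has at most $k-1$ vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Let $m=\lfloor k/6\rfloor$. Take a large round portion of the hexagonal tiling, replace each edge by a path with $m$ edges, and turn each hexagon into a clique on its $6m$ vertices. This is a $k$-map graph. It is also partial $k$-framed, since the outer face can be triangulated with one new vertex.

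Adjacent hexagons share $m+1$ vertices. As the portion grows, the ratio of edges to vertices therefore tends to
\[
\frac{\binom{6m}{2}-3\binom{m+1}{2}}{3(m-1)+2}=\frac{33m^2-9m}{6m-2}>\frac{11m}{2}.
\]
A graph with $n$ vertices and a book embedding on $b$ pages has at most $(b+1)n$ edges~\cite{BK}. So $b+1>11m/2$ for a sufficiently large portion.
\end{proof}

\section{Conclusions and open problems}\label{sec:open}

A bound on the number of crossings per edge suffices to bound the book thickness, on any fixed surface. We have not determined the optimal dependence on $h$. Complete graphs on $\Theta(\sqrt h)$ vertices are $h$-planar and need $\Omega(\sqrt h)$ pages, and $O(\sqrt h)$ is the order attained in~\cite{Bek} for framed graphs. Whether $O(\sqrt h)$ pages suffice for all $h$-planar graphs remains open. The logarithm in our bound comes only from Theorem~\ref{th:davies}, but going below linear would require a different ordering.

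For $k$-framed and $k$-map graphs, the coefficient of $k$ now lies between $11/12$ and $5/2$, and its exact value is unknown. Our constants are large, so the earlier bounds remain the best ones for $1$-planar graphs and for small $k$. It would be interesting to find a small explicit bound for $2$-planar graphs.

\end{document}
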